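\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathcal F}\newcommand{\q}{\mathsf q}
\newcommand{\D}{\mathsf D}\newcommand{\II}{\mathsf I}
\newcommand{\n}{\mathfrak n}\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Lip}{Lip}
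\DeclareMathOperator{\tr}{tr}

\title[A Jarn\'ik--Besicovitch dichotomy]{A Jarn\'ik--Besicovitch dichotomy for analytic self-conformal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $K$ be the attractor of a finite system of real-analytic contractions of an interval satisfying the open set condition. We prove a dichotomy. Either the maps are M\"obius transformations generating a group virtually contained in $\PGL_2(\Z)$, and every point of $K$ is badly approximable; or, for all $v>1$ close to $1$, the $q^{-v}$-well approximable numbers in $K$ have Hausdorff dimension $\dim_HK-1+2/(v+1)$. No nonlinearity or Diophantine hypothesis is imposed. In particular the formula holds for sets on which equidistribution with a polynomial rate fails, such as Liouville translates of continued fraction Cantor sets. Without any separation condition, the very well approximable numbers have full dimension in $K$ unless the first alternative holds.
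\end{abstract}
\maketitle

\section{Introduction}
Given $\psi:\N\to\R_+$, let $W(\psi)$ be the set of real $x$ for which $|qx-p|<\psi(q)$ has infinitely many solutions $(p,q)\in\Z\times\N$. We write $W(v)$ when $\psi(q)=q^{-v}$. The elements of $\mathrm{VWA}=\bigcup_{v>1}W(v)$ are called very well approximable.

\begin{theorem*}[Jarn\'ik \cite{Ja}; Besicovitch \cite{Be}]
For $v\ge1$ we have $\dim_HW(v)=2/(v+1)$.
\end{theorem*}

Mahler \cite{Ma} asked how well the points of the middle-third Cantor set can be approximated by rationals. Two conjectures put his question in terms of dimension.

\begin{conjecture*}[Levesley, Salp, and Velani \cite{LSV}; Bugeaud and Durand \cite{BD}]
For the middle-third Cantor set $K$, we have $\dim_H(\mathrm{VWA}\cap K)=\dim_HK$ and, for $v>1$,
$$\dim_H(W(v)\cap K)=\max\Big\{\dim_HK-1+\frac2{v+1},\ \frac{\dim_HK}{v+1}\Big\}.$$
\end{conjecture*}

For $v$ near $1$ the prediction is that codimensions add:
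\begin{equation}\label{formula}
\dim_H(W(v)\cap K)=\dim_HK-1+\frac2{v+1}.
\end{equation}
Yu \cite{Yu} and Chow, Varj\'u, and Yu \cite{CVY} proved this for thick missing digit sets. Chen \cite{Ch} treated all self-similar sets with the open set condition, using the effective equidistribution theorems of Khalil and Luethi \cite{KL} and of B\'enard, He, and Zhang \cite{BHZ}. For $v$ near $1$, Chen obtained the upper bound in \eqref{formula} and a lower bound $\dim_HK-C(v-1)/(v+1)$, which settles the first conjecture. He and Liao \cite{HL1,HL2} then proved \eqref{formula} for these sets and $v$ near $1$, together with its analogue in $\R^d$. Shao \cite{Sh} extended the Khintchine theorem of \cite{BHZ} to smooth images of self-similar measures.

All these results rely on an underlying affine system. For nonlinear systems \eqref{formula} can fail completely: the set $E_2$ generated by $1/(x+1)$ and $1/(x+2)$ on $[1/3,3/4]$ contains only badly approximable numbers. We show that examples of this kind are the only obstruction.

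An \emph{analytic IFS} is a finite family $\F=\{f_1,\dots,f_l\}$ of real-analytic self-maps of a compact interval $I$ with $0<|f_i'|<1$. Its attractor $K=\bigcup f_i(K)$ is always assumed to have more than one point. The \emph{open set condition} asks for a nonempty open $U\subset I$ whose images $f_i(U)$ are disjoint and contained in $U$. Put $G=\PGL_2(\R)$ and $\Gamma=\PGL_2(\Z)$. If all the $f_i$ are M\"obius maps, $H$ denotes the subgroup of $G$ that they generate. We call $\F$ \emph{arithmetic} if its maps are M\"obius and $H\cap\Gamma$ has finite index in $H$.

\begin{theorem}\label{main}
Let $\F$ be an analytic IFS satisfying the open set condition.
\begin{enumerate}
\item If $\F$ is arithmetic, then every point of $K$ is badly approximable.
\item Otherwise there is $J>0$ such that \eqref{formula} holds for all $1<v<1+J$.
\end{enumerate}
\end{theorem}

Affine systems are never arithmetic, so this contains the known formula for self-similar subsets of $\R$. It also applies to every system containing a non-M\"obius map, and to $E_2+a$ for \emph{every} irrational $a$.

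For general $\psi$ there is a second obstruction, which we also determine. For $\q\in\PGL_2(\Q)$, let $N(\q)$ be the largest absolute value of an entry of a primitive integer matrix representing $\q$. A non-arithmetic system is of \emph{Liouville type} if its maps are M\"obius, $H\cap g^{-1}\Gamma g$ has finite index in $H$ for some $g\in G$, and for every $C$ there are infinitely many $\q\in\PGL_2(\Q)$ with $d(\q g,1)<N(\q)^{-C}$. An example is the system generating $E_2+a$ with $a$ a Liouville number. The \emph{lower order} of $\psi$ is $\liminf_q\,(-\log\psi(q))/\log q$.

\begin{theorem}\label{general}
Let $\F$ be a non-arithmetic analytic IFS satisfying the open set condition. There is $J>0$ such that every non-increasing $\psi$ of lower order $v\in(1,1+J)$ satisfies
$$\dim_H(W(\psi)\cap K)\le\dim_HK-1+\frac2{v+1},$$
with equality if $\F$ is not of Liouville type. If $\F$ is of Liouville type, then for each $v>1$ some non-increasing $\psi$ of lower order $v$ has $W(\psi)\cap K=\emptyset$.
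\end{theorem}

Our last statement needs no separation condition.

\begin{corollary}
For every analytic IFS, $\dim_H(\mathrm{VWA}\cap K)=\dim_HK$ unless $\F$ is arithmetic, in which case $\mathrm{VWA}\cap K=\emptyset$.
\end{corollary}
\begin{proof}
The proof of Theorem \ref{main}(1) does not use separation, so assume that $\F$ is not arithmetic. We use the notation of \S\ref{ifs}. Let $d<\dim_HK$ and let $m$ be large. A maximal family of words $w\in W_m$ with disjoint intervals $f_w(I)$ has at least $e^{dm}$ members, because bounded enlargements of these intervals cover $K$. Pick distinct members $a,b,w_1,\dots,w_l$ and replace each $w_i$ by the two words $w_ia$ and $w_ibi$.

The resulting system satisfies the open set condition. Its attractor lies in $K$ and has dimension at least $d-O(1/m)$. Each $f_i$ is, on some interval, a composition of the new maps and their inverses. By analytic continuation, the new system is therefore not arithmetic. Apply Theorem \ref{main}(2) to it, and let $v\downarrow1$, $m\to\infty$ and $d\uparrow\dim_HK$.
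\end{proof}

\begin{remark}
We do not determine the optimal $J$, and the Bugeaud--Durand conjecture for all $v$ is not settled here. Some restriction on $v$ is necessary when $\dim_HK<1$, since the right side of \eqref{formula} eventually becomes negative. Analyticity cannot be relaxed to smoothness. Indeed, there is a $C^\infty$ diffeomorphism close to the identity that sends one point of $E_2$ to a Liouville number and is a rational translation near every other point of $E_2$. The image of $E_2$ is the attractor of a smooth IFS and contains exactly one very well approximable number.
\end{remark}

The equidistribution argument has three phases: initial dimension, bootstrap, and mixing. This scheme comes from B\'enard and He \cite{BH} and from \cite{BHZ}, and Proposition \ref{increment} is a linear case of the multislicing theorem of \cite{BH}. A nonlinear IFS does not define a random walk. We compensate by proving the initial dimension estimate \emph{conditionally on an arbitrarily long suffix}, after which different branches move by almost the same group element. For systems of Liouville type there are infinitely many scales at which equidistribution fails. At those scales we prove an upper bound directly, by a congruence transfer operator estimate in the spirit of Magee, Oh, and Winter \cite{MOW}. Discarding a few bad branches in the lower bound is an idea of \cite{HL2}.

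\subsection*{Overview}
Section \ref{prelim} collects preliminaries. Section \ref{sep} shows that two random branches of a non-arithmetic system rarely agree modulo $\Gamma$, and \S\ref{equi} deduces effective equidistribution. The upper and lower bounds are proved in \S\ref{upper} and \S\ref{lower}.

\section{Preliminaries}\label{prelim}
From now on $\F$ satisfies the open set condition, and $s=\dim_HK\in(0,1]$.

\subsection{Self-conformal measures}\label{ifs}
For a word $w=i_1\cdots i_n$ put $f_w=f_{i_1}\circ\cdots\circ f_{i_n}$ and $r_w=\max_I|f_w'|$. Bounded distortion gives $|f_w'|\asymp r_w$ and $|f_w^{(i)}|\lesssim r_w$ on $I$ for $1\le i\le5$. Distinct words give distinct maps. A \emph{cut set} is a finite set of words whose cylinders $[w]$ partition $\Omega=\{1,\dots,l\}^{\N}$. For real $m\ge1$, the minimal words with $r_w\le e^{-m}$ form a cut set $W_m$. Its words have $r_w\asymp e^{-m}$ and length $\asymp m$.

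The following facts are standard \cite{FL,PRSS}. There is a probability measure $\tilde\mu$ on $\Omega$ whose image $\mu$ under the coding map $\pi:\Omega\to K$ satisfies
$$\mu(B(x,r))\asymp r^s\qquad(x\in K,\ 0<r\le1).$$
The image of $\tilde\mu|_{[w]}$ is $\mu_w=(f_w)_*(|f_w'|^s\mu)$, which has mass $p_w\asymp r_w^s$. There is also a positive Lipschitz function $\chi$ on $K$ such that the weights
$$P_w(y)=|f_w'(y)|^s\chi(f_wy)/\chi(y)\asymp p_w$$
sum to $1$ over the words of any given length. They satisfy $P_{wu}(y)=P_w(f_uy)P_u(y)$, and $\log P_w$ is Lipschitz uniformly in $w$.

We also use \emph{lazy words}, which may contain an extra letter $0$ with $f_0=\mathrm{id}$. Their weights are $\tilde P_w=2^{-|w|}P_{\bar w}$, where $\bar w$ is $w$ with its zeros deleted. For a word $u$ of length $k\ge1$,
\begin{equation}\label{lazy}
P_u\lesssim\sqrt k\sum_{|w|=2k,\ \bar w=u}\tilde P_w.
\end{equation}

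\subsection{The space of lattices}
We represent elements of $G$ by matrices of determinant $\pm1$, and identify $\Gamma g\in X=\Gamma\backslash G$ with the lattice of row vectors $\Z^2g$. Fix a left-invariant Riemannian metric on $G$, and write $d$ for the distances on $G$ and $X$. Let $m_X$ be the Haar probability measure on $X$. The \emph{height} $\hgt(x)$ is the inverse square of the length of a shortest nonzero vector of $x$. Let $A(x,\eta)\in G$ be the map $\zeta\mapsto x+\eta\zeta$. Then
\begin{equation}\label{dani}
\|(q,-p)A(x,\eta)\|^2=q^2|\eta|+(qx-p)^2/|\eta|.
\end{equation}
We identify the Lie algebra with the vector fields $Z(\zeta)\partial_\zeta$, $\deg Z\le2$, so that $\Ad$ is push-forward. We use the following standard facts.
\begin{itemize}
\item[(X1)] Right multiplication by $g$ is $O(\|g\|^2)$-Lipschitz, $\log\hgt$ is Lipschitz, and $m_X\{\hgt\ge Y\}\lesssim1/Y$.
\item[(X2)] The injectivity radius at $x$ is $\gtrsim1/\hgt(x)$. For $g,g'\in G$, there are $O_R(\hgt(\Gamma g))$ elements $\gamma\in\Gamma$ with $\|g'^{-1}\gamma g\|\le R$.
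\item[(X3)] Put $\|\varphi\|_{\Lip}=\|\varphi\|_\infty+\Lip\varphi$. There is $c_0>0$ such that, if $\int\varphi\,dm_X=0$, then $|\int\varphi(x)\varphi(xA(z,1))\,dm_X|\lesssim(1+|z|)^{-c_0}\|\varphi\|_{\Lip}^2$; see \cite{KM}.
\end{itemize}
For $y\in I$ and $t\ge0$ define the frame
$$A_t(w,y)=A\big(f_w(y),e^{-t}f_w'(y)\big).$$
If the maps are M\"obius, $A_0(w,y)^{-1}f_w$ stays in a compact subset of $G$, by bounded distortion. Hence $A(x,\eta)^{-1}f_w$ is bounded whenever $x\in f_w(I)$ and $r_w\asymp\eta$.

\begin{proof}[Proof of Theorem \ref{main}(1)]
The points $\Gamma f_w$ form a finite set, so $\hgt(\Gamma A(x,\eta))\lesssim1$ for $x\in K$ and $0<\eta\le1$. Taking $\eta=c/q^2$ in \eqref{dani}, with $c$ small, gives $q|qx-p|\gtrsim1$.
\end{proof}

\subsection{Three lemmas}
\begin{lemma}\label{height}
For $0<\eta\le1\le Y$ we have $\mu\{x:\hgt(\Gamma A(x,\eta))>Y\}\lesssim Y^{-s}$.
\end{lemma}
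\begin{proof}
Put $Q=(Y\eta)^{-1/2}$. By \eqref{dani}, the set is covered by the balls $B(p/q,1/(YqQ))$ over reduced fractions with $q\le Q$. The balls $B(p/q,1/(2qQ))$ are disjoint. If $Y\ge4$, regularity shows that each small ball has $O(Y^{-s})$ times the measure of the large one.
\end{proof}

\begin{lemma}\label{sublevel}
Let $w,w'\in W_m$, $j\ge0$, $Y\ge1$ and $0<\eps\le\lambda\le1$. Let $S$ be the set of $y\in K$ with $\hgt(\Gamma A_j(w,y))\le Y$ for which there is $\gamma\in\Gamma$ such that $g=A_j(w',y)^{-1}\gamma A_j(w,y)$ and $\Delta=e^{m+j}(\gamma f_w-f_{w'})$ satisfy
$$\|g\|\le R,\qquad|\Delta(y)|\le\eps,\qquad\max_{1\le i\le4}e^{-ij}|\Delta^{(i)}(y)|\ge\lambda.$$
Then $\mu(S)\lesssim_RY\lambda^{-2}\eps^{s/4}$.
\end{lemma}
\begin{proof}
Cut $I$ into intervals $I'$ of length $c_R\lambda e^{-j}$. Only $O_R((\lambda e^{-j})^{-s})$ of them meet $K$. On each one the frames vary by bounded elements of $G$, so by (X2) only $O_R(Y)$ elements $\gamma$ occur. Fix one, and a corresponding $y\in I'$. With $F_w(\zeta)=A_j(w,y)^{-1}f_w(y+e^{-j}\zeta)$, we have
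\begin{equation}\label{Delta}
\Delta(y+e^{-j}\zeta)=e^mf_{w'}'(y)\,(g\circ F_w-F_{w'})(\zeta).
\end{equation}
Here $F_w(0)=0$, $F_w'(0)=1$, and the derivatives of orders $2$ to $5$ are $O(e^{-j})$. Since $|g(0)|\lesssim1$, the pole of $g$ is at distance $\gtrsim_R1$ from $0$. So $|\Delta^{(i)}|\lesssim_Re^{ij}$ on $I'$ for $i\le5$, and for some $1\le i\le4$ we have $|\Delta^{(i)}|\ge\lambda e^{ij}/2$ throughout $I'$. Therefore $I'\cap\{|\Delta|\le\eps\}$ consists of $O(1)$ intervals of length $O(e^{-j}(\eps/\lambda)^{1/4})$. Sum their measures.
\end{proof}

\begin{lemma}\label{rational}
There is an absolute constant $C$ with the following property. Let $B\ge2$, and let $g\in G$ and $\gamma_1,\gamma_2,\gamma_1',\gamma_2'\in\Gamma$ have norm at most $B$. Suppose that $\gamma_1,\gamma_2$ have no common eigenvector in $\mathbb C^2$, and that $d(g\gamma_ig^{-1},\gamma_i')\le\eps\le B^{-C}$ for $i=1,2$. Then $d(g,\q)\le B^C\eps$ for some $\q\in\PGL_2(\Q)$ with $N(\q)\le B^C$.
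\end{lemma}
\begin{proof}
For suitable signs, $g$ solves the integer linear system $M\gamma_i=\pm\gamma_i'M$ up to an error $B^{O(1)}\eps$. The nonzero singular values of this system are at least $B^{-O(1)}$. So $g$ is within $B^{O(1)}\eps$ of the kernel, which is thus nonzero. By Schur's lemma the kernel is a line spanned by an invertible matrix. By Cramer's rule this matrix can be taken integral, with entries at most $B^{O(1)}$.
\end{proof}

\subsection{Notations}
We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ if also $b\lesssim a$. Implied constants, and the positive constants $c,C$, may depend on $\F$ and on parameters that have been fixed. Probabilities refer to independent $w,w'\in W_m$ with law $(p_w)$ and $y\in K$ with law $\mu$.

\section{Separation of branches}\label{sep}
Assume from now on that $\F$ is not arithmetic. Let $R$ be a constant depending only on $\F$, to be chosen in Lemma \ref{initial}. Let $\Pi(m,t)$ be the probability that some $\gamma\in\Gamma$ satisfies
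\begin{equation}\label{collide}
\|A_0(w',y)^{-1}\gamma A_0(w,y)\|\le R\quad\text{and}\quad|\gamma f_w(y)-f_{w'}(y)|\le e^{-m-t}.
\end{equation}

Say that $\F$ \emph{has a finite orbit} if its maps are M\"obius and $\Gamma gH$ is finite for some $g\in G$. Equivalently, $H\cap g^{-1}\Gamma g$ has finite index in $H$. In that case fix such a $g$. It is not in $\PGL_2(\Q)$, since $\F$ is not arithmetic. Define $L(m)\ge0$ by
$$e^{-L(m)}=\min\big(\{1\}\cup\{d(\q g,1):N(\q)\le e^{C_0m}\}\big),$$
where $C_0$ is fixed in \S\ref{finiteorbit}. For all other systems put $L(m)=0$.

\begin{proposition}\label{separation}
There are $T,c>0$ such that $\Pi(m,t)\lesssim e^{-cm}$ whenever $t\ge L(m)+Tm$.
\end{proposition}

The proof occupies this section.

\subsection{Nonlinearity and the Schwarzian derivative}
Let $\D_1f=f''/f'$, and let $\D_2f$ be the Schwarzian derivative of $f$. For $k=1,2$,
$$\D_k(f\circ h)=(\D_kf\circ h)(h')^k+\D_kh.$$
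So the functions $\D_kf_w$ are uniformly bounded, and $\D_kf_{uw}=\D_kf_w+O(r_w^k)$. Call $\D_k$ \emph{degenerate} if there is an analytic function $\Theta_k$ on $I$ such that
\begin{equation}\label{cob}
\D_kf_w=\Theta_k-(\Theta_k\circ f_w)(f_w')^k\quad\text{for all }w.
\end{equation}

\begin{lemma}\label{uni}
Suppose that $\D_k$ is not degenerate. For $y\in K$ and any interval $I'$ of length $O(e^{-m/2})$, the words $w\in W_m$ with $\D_kf_w(y)\in I'$ have total weight $O(e^{-cm})$.
\end{lemma}
\begin{proof}
For a left-infinite word $\omega$, the functions $\D_kf_w$, with $w$ running over the suffixes of $\omega$, converge on a complex neighbourhood of $I$ to a limit $\D^\omega$. If all the limits agreed on $K$, they would agree on $I$ and give \eqref{cob}. So some difference $\D^\omega-\D^{\omega'}$ is nonzero at a point of $K$, and hence on a small interval $f_u(I)$. Then $\D^{\omega u}-\D^{\omega'u}$ has no zero on $I$. Truncating, we obtain words $a,b$ of the same length $\ell$ with $|\D_kf_{wa}-\D_kf_{w'b}|\ge c_1>0$ on $I$ for all $w,w'$.

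Let $b_n(r)$ be the supremum, over $y\in K$ and $|I'|\le r$, of the $P(y)$-weight of the words $w$ of length $n$ with $\D_kf_w(y)\in I'$. Split such words according to their last $\ell$ letters. If $r<c_1$, one of the suffixes $a,b$ does not occur, so $b_{n+\ell}(r)\le(1-c)b_n(Cr)$. Iterate this $\asymp m$ times, and sum over the $O(m)$ lengths that occur in $W_m$.
\end{proof}

Put $\Delta=e^m(\gamma f_w-f_{w'})$. By \eqref{dani} the points $\Gamma A_0(w,y)$ have height $O(e^m)$. By Lemma \ref{sublevel}, for $t\ge Tm$ with $T$ large, we may therefore restrict \eqref{collide} to the event
\begin{equation}\label{jets}
|\Delta^{(i)}(y)|\le e^{-5m}\qquad(0\le i\le4),
\end{equation}
at a cost $O(e^{-m})$. Since $\D_2(\gamma f_w)=\D_2f_w$, on this event $\D_2f_w-\D_2f_{w'}$ and its derivative are $O(e^{-5m})$ at $y$. In each of the next three cases, \eqref{jets} has probability $O(e^{-cm})$.

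\medskip\noindent\textbf{Case 1: $\D_2$ is not degenerate.} Apply Lemma \ref{uni}.

\medskip\noindent\textbf{Case 2: $\D_1$ is degenerate.} Then $\D_1f_w(y)-\D_1f_{w'}(y)=O(e^{-m})$. At $x=f_w(y)$, \eqref{jets} gives $|\gamma x|\lesssim1$, $|\gamma'(x)|\asymp1$ and $|\D_1\gamma(x)|\lesssim1$. So $\gamma$ lies in a fixed finite set. Given $w,y,\gamma$, the words $w'$ with $|f_{w'}(y)-\gamma x|\le e^{-m}$ have weight $O(e^{-sm})$.

\medskip\noindent\textbf{Case 3: $\D_2$ is degenerate with $\Theta_2\not\equiv0$, and $\D_1$ is not degenerate.} Since $\Theta_2$ is analytic, outside an event of probability $O(e^{-cm})$ we have $|\Theta_2|\ge e^{-m/2}$ at both $f_w(y)$ and $f_{w'}(y)$. The function $E_w=\Theta_2-\D_2f_w=(\Theta_2\circ f_w)(f_w')^2$ then satisfies
$$|E_w(y)|\gtrsim e^{-5m/2},\qquad E_w'(y)/E_w(y)=2\D_1f_w(y)+O(e^{-m/2}),$$
and so does $E_{w'}$. Hence \eqref{jets} implies $\D_1f_w(y)-\D_1f_{w'}(y)=O(e^{-m/2})$. Apply Lemma \ref{uni}.

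\medskip
In the remaining case all the $f_i$ are M\"obius and $\D_1$ is not degenerate. The $f_i$ have no common fixed point. Indeed, such a point would lie outside $I$, and if a M\"obius map $M$ sent it to $\infty$, then \eqref{cob} would hold with $\Theta_1=\D_1M$. As the $f_i$ are hyperbolic, $H$ is non-elementary. Every system with a finite orbit also has $H$ non-elementary, because two hyperbolic elements of a discrete group cannot share exactly one fixed point.

For M\"obius systems, \eqref{collide} says that $k=f_{w'}^{-1}\gamma f_w$ is bounded and moves $y$ by $O(e^{-t})$. There are $O(e^m)$ such $\gamma$ for given $w,w'$. If $d(k,1)\ge e^{-L'}$ with $L'\ge0$, the quadratic polynomial defining the fixed points of $k$ has norm $\gtrsim e^{-L'}$, and its value at $y$ is $O(e^{-t})$. Thus
\begin{equation}\label{mob}
\Pi(m,t)\lesssim\mathbb P\big(d(\Gamma f_w,\Gamma f_{w'})\le e^{-L'}\big)+e^{m-(t-L')s/2}.
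\end{equation}
It remains to show that the first term is $O(e^{-cm})$ for some $L'=L(m)+O(m)$.

\subsection{M\"obius systems with a finite orbit}\label{finiteorbit}
Fix a free normal subgroup $H'$ of finite index in $H$ with $gH'g^{-1}\subset\PSL_2(\Z)$. Suppose that more than $Cm$ words $w\in W_m$ have $\Gamma f_w$ within $e^{-L'}$ of one point. Among them, consider those with $f_w$ in the most frequent coset of $H'$. Their quotients $f_wf_{w'}^{-1}$, for fixed $w'$, are distinct elements of $H'$ of word length $O(m)$. If $C$ is large they do not all lie in a cyclic subgroup, so two of them, $u_1$ and $u_2$, do not commute.

Each $u_i$ is within $e^{O(m)-L'}$ of $\Gamma$, and the elements $gu_ig^{-1}\in\Gamma$ have no common eigenvector. Lemma \ref{rational}, applied to $g^{-1}$, gives $\q$ with $N(\q)\le e^{C_0m}$ and $d(\q g,1)\le e^{O(m)-L'}$. This fixes $C_0$, and it is impossible for $L'=L(m)+C'm$ with $C'$ large. So the first term of \eqref{mob} is $O(me^{-sm})$.

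\subsection{Non-elementary M\"obius systems without a finite orbit}
We first prove an isoperimetric inequality at very fine scales.

\begin{lemma}\label{folner}
There is $\eps>0$ with the following property. Let $n\ge1/\eps$ and $0<r\le e^{-n/\eps}$. Let $V\subset X$ be a nonempty set of at most $e^n$ points, all of height at most $e^n$. Then either $V$ lies within $r/\eps$ of a subset with at most $(1-\eps)|V|$ points, or, for some $i$, at most $(1-\eps)|V|$ points $x\in V$ satisfy $d(xf_i,V)\le r$.
\end{lemma}
\begin{proof}
Suppose that there is a sequence of counterexamples with $\eps\to0$. Deleting $o(|V|)$ points, we may assume that $V$ is $r/\eps$-separated. For each fixed $h\in H$, all but $o(|V|)$ points $x\in V$ then have a unique point $x\cdot h\in V$ within $O_h(r)$ of $xh$, and $x\mapsto x\cdot h$ is injective. Call a quantity \emph{moderate} if it is $e^{O(n)}$, and write $g\approx g'$ if $d(g,g')\le e^{O(n)}r$. Two elements of $\PGL_2(\Q)$ with moderate $N$ that are $\approx$ are eventually equal. Lift $V$ to elements of $G$ of moderate norm.

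\medskip\noindent\textbf{Step 1. Most points of $V$ are commensurable.}
Choose a Schottky subgroup of $H$ freely generated by $u_1,u_2,u_3$. Its nontrivial elements have traces bounded away from $\pm2$. Form the labelled graph on $V\times V$ with edges from $(x,x')$ to $(x\cdot u_k,x'\cdot u_k)$. It has $(3-o(1))|V|^2$ edges. Repeatedly delete vertices of degree at most $2$. If $M$ vertices remain, then $(3-o(1))|V|^2\le2(|V|^2-M)+3M$, so $M=(1-o(1))|V|^2$.

From a remaining vertex $(g,g')$ there start at least $2^\ell$ non-backtracking paths of length $\ell$, labelled by distinct reduced words. For $\ell=10\lceil n\rceil$, more than $4\ell+1$ of them have the same endpoint. We obtain more than $4\ell+1$ elements of length at most $2\ell$ that label closed paths at $(g,g')$. They cannot lie in one cyclic group, so two of them, $u$ and $u'$, do not commute. Each of the conjugates of $u$ and $u'$ by $g$ and by $g'$ is $\approx$ a moderate element of $\Gamma$. The commutator of the two elements attached to $g$ has trace different from $2$, so they have no common eigenvector. By Lemma \ref{rational}, $g'g^{-1}$ is $\approx$ a rational element with moderate $N$.

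Consequently there is $g_0\in V$ such that all but $o(|V|)$ elements $g\in V$ satisfy $g\approx\q_gg_0$, with $N(\q_g)$ moderate. Fix $h\in H$. When $g$ and $g\cdot h$ are both of this kind, $\gamma gh\approx g\cdot h$ for some $\gamma\in\Gamma$, and so
$$g_0hg_0^{-1}\approx\q_g^{-1}\gamma^{-1}\q_{g\cdot h}=:\bar h.$$
By uniqueness, $\bar h$ does not depend on $g$, and eventually $\overline{hh'}=\bar h\,\bar h'$. Moreover $\Gamma\q_g\bar h=\Gamma\q_{g\cdot h}$.

\medskip\noindent\textbf{Step 2. Integrality of traces.}
Let $H_2\subset\SL_2(\R)$ be generated by the commutators $[h^2,h'^2]$ with $h,h'\in H$. Fix $k\in H_2$, written as a product of such commutators. Replacing each $h$ by $\bar h$ gives $\bar k\in\SL_2(\Q)$, with $\tr\bar k\to\tr k$. Let $\Sigma\subset H$ be the finite set of subwords of this product.

For a prime $p$, map the $\q_g$ to the vertex set $\PGL_2(\Z_p)\backslash\PGL_2(\Q_p)$ of the Bruhat--Tits tree, and let $\lambda_p$ be the image of the uniform measure. Far enough along the sequence, for all $p$ at once, each $\bar h$ with $h\in\Sigma$ changes the $\lambda_p$-mass of every set by less than $1/20$. Call an edge \emph{$\tau$-balanced} if both of its sides have mass at least $1/2-\tau$. For $\tau<1/6$ these edges form a finite path, possibly empty.

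If no edge is $1/20$-balanced, orient each edge towards its heavier side. The orientation has a unique sink, and the elements $\bar h$ fix it. Otherwise, each $\bar h$ maps the $1/20$-balanced path into the $1/10$-balanced path, and the latter into the $3/20$-balanced path. Identify this last path with a segment of $\Z$. On the $1/10$-balanced path, $\bar h$ agrees with a unique isometry $\iota(h)$ of $\Z$, and $\iota$ is multiplicative within $\Sigma$. Squares of isometries of $\Z$ commute, so $\iota(k)=1$.

In both cases $\bar k$ fixes a vertex, so $\tr\bar k\in\Z_p$. As $p$ is arbitrary, $\tr\bar k\in\Z$. Hence eventually $\tr k=\tr\bar k\in\Z$.

\medskip\noindent\textbf{Step 3. A finite orbit.}
Choose $k_1,k_2\in H_2$ with no common eigenvector. Such a pair is determined up to $\mathrm{GL}_2(\R)$-conjugacy by the traces of $k_1$, $k_2$ and $k_1k_2$. By Step 2 we may therefore conjugate $H$ so that $k_1,k_2\in\SL_2(\Q)$. Every element of $H_2$ has integral traces against the basis $1,k_1,k_2,k_1k_2$ of $M_2(\Q)$. So $\Z[H_2]$ is an order of $M_2(\Q)$, and $H$ normalizes it. By the Skolem--Noether theorem, $H\subset\PGL_2(\Q)$. Also $H$ permutes the finitely many maximal orders containing $\Z[H_2]$, and the normalizer of each is a conjugate of $\Gamma$. Thus $\F$ has a finite orbit, a contradiction.
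\end{proof}

We turn this into a probability estimate with a concave potential, following an idea of Lov\'asz and Simonovits \cite{LS}. Put $\nu_k^y=\sum_{|w|=k}\tilde P_w(y)\delta_{\Gamma f_w}$, the sum being over lazy words. Then
\begin{equation}\label{rec}
\nu_{k+j}^y(E)=\sum_{|u|=j}\tilde P_u(y)\,\nu_k^{f_uy}(Ef_u^{-1}),\qquad\nu_k^y\le(1+C|y-y'|)\nu_k^{y'}.
\end{equation}
Let $a_k(r)$ be the supremum of $\nu_k^y(E)/\sqrt M$ over $y\in K$ and all unions $E$ of $M$ balls of radius $r$. We claim that there are constants $j,c,C$ with
\begin{equation}\label{contract}
a_{k+j}(r)\le(1-c)\,a_k(Cr)\qquad\text{if }k+j\le n,\ r\le e^{-Cn},\ n\ge C.
\end{equation}

Write $a=a_k(Cr)$, with $C$ to be taken large after $j$. After doubling $r$, we may assume that the set $V$ of centres of $E$ lies in the support of $\nu_{k+j}^y$. Then Lemma \ref{folner} applies, with $n$ and $r$ replaced by constant multiples. Each value $\nu_k^{f_uy}(Ef_u^{-1})$ in \eqref{rec} is at most $a\sqrt M$. In the first alternative of the lemma, each is at most $a\sqrt{(1-\eps)M}$, and we are done.

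In the second alternative, take a maximal matching between intersecting balls of $E$ and of $Ef_i^{-1}$. It has $M_1\le(1-\eps)M$ pairs. The sets $E\cap Ef_i^{-1}$ and $E\cup Ef_i^{-1}$ are covered by $M_1$ and $2M-M_1$ balls of radius $O(r)$, respectively. Let $u_0$ be the letter $1$ repeated $j-1$ times. By \eqref{rec}, the two values belonging to $u=u_00$ and $u=u_0i$ have sum at most
$$(1+O(r_{u_0}))\,a\big(\sqrt{M_1}+\sqrt{2M-M_1}\big)\le(2-\eps^2/8)\,a\sqrt M,$$
provided $j$ is large. The weights of these two words are bounded below, so \eqref{contract} follows.

Iterating, we get $a_n(e^{-C'n})\lesssim e^{-c'n}$. By \eqref{lazy}, and summing over the lengths of words in $W_m$, the first term of \eqref{mob} is $O(e^{-cm})$ for some $L'=O(m)$. This completes the proof of Proposition \ref{separation}.\qed

\section{Effective equidistribution of self-conformal measures}\label{equi}

\begin{theorem}\label{eq}
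There are $T\ge1/s$, $\kappa>0$ and $\theta\in(0,1)$ with the following property. If $m\ge1$ and $0<\eta\le e^{-L(m)-Tm}$, there is a cut set $U$, whose words satisfy $r_u\asymp\eta e^{\theta m}$, such that for every bounded Lipschitz function $\varphi$ on $X$,
$$\sum_{u\in U}\Big|\int\varphi(\Gamma A(x,\eta))\,d\mu_u(x)-p_u\int\varphi\,dm_X\Big|\lesssim e^{-\kappa m}\|\varphi\|_{\Lip}.$$
\end{theorem}

We may assume that $m$ is large. An event is \emph{negligible} if its probability is $O(e^{-cm})$, uniformly in the admissible values of $t$. For $w\in W_m$ put $x_t(w,y)=\Gamma A_t(w,y)$ and
$$M_t^r(w,y)=\sum\{p_{w'}:w'\in W_m,\ d(x_t(w',y),x_t(w,y))\le r\}.$$
Say that $\mathbf P(\alpha)$ holds if there are $T,\theta_0>0$ such that, for each fixed $\theta\in(0,\theta_0)$ and $r=e^{-\theta m}$, the event $M_t^r>r^\alpha$ is negligible for $t\ge L(m)+Tm$.

\subsection{Initial dimension}
\begin{lemma}\label{initial}
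$\mathbf P(s^2/16)$ holds.
\end{lemma}
\begin{proof}
Suppose that $d(x_t(w',y),x_t(w,y))\le r$. Choose $\gamma\in\Gamma$ realizing this distance, and put $g_j=A_j(w',y)^{-1}\gamma A_j(w,y)$. For some real $a_1,\dots,a_4$,
$$g_j=\begin{pmatrix}a_1&e^ja_2\\e^{-j}a_3&a_4\end{pmatrix},\qquad a_1,a_4=1+O(r),\quad|a_2|\lesssim re^{-t},\quad|a_3|\lesssim re^t.$$
Let $j\ge0$ be the least integer with $|a_3|\le e^j$. Then $e^{j-t}\lesssim r$ and $\|g_j\|\le3$. By \eqref{Delta}, the function $\Delta=e^{m+j}(\gamma f_w-f_{w'})$ satisfies
$$|\Delta(y)|\lesssim re^{j-t},\qquad e^{-2j}|\Delta''(y)|\asymp|g_j''(0)+O(e^{-j})|.$$
If $j\ge1$, then $|g_j''(0)|\gtrsim1$. So there is a constant $j_0$, depending only on $\F$, such that $e^{-2j}|\Delta''(y)|\gtrsim1$ whenever $j\ge j_0$.

Set $R=3e^{j_0}$. If $j<j_0$, then \eqref{collide} holds. For each $j\ge j_0$ put $Y_j=e^{(t-j)s/8}$. The law of $f_w(y)$ is comparable to $\mu$, so Lemmas \ref{height} and \ref{sublevel} bound the probability of this value of $j$ by
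$$O\big(Y_j^{-s}+Y_je^{(j-t)s/4}\big)=O\big(e^{(j-t)s^2/8}\big).$$
Summing over $j$ gives $\mathbb EM_t^r\lesssim\Pi(m,t)+r^{s^2/8}$. For small $\theta$, Proposition \ref{separation} and Markov's inequality finish the proof.
\end{proof}

\subsection{Increasing the dimension}
We use Bourgain's projection theorem \cite{Bo}, in the form given by W.~He \cite[Theorem 1]{He}.

\begin{theorem*}[Bourgain; He]
Given $0<\alpha<3$ and $\alpha_1>0$, there is $\eps_0>0$ such that the following holds for small $\varrho$. Let $S$ be a $\varrho$-separated subset of the unit ball of $\R^3$ with $|S|\ge\varrho^{-\alpha+\eps_0}$, and let $\sigma$ be a probability measure on the unit sphere. Suppose that for all $\rho\ge\varrho$, each $\rho$-ball contains at most $\varrho^{-\eps_0}\rho^{\alpha_1}|S|$ points of $S$, and the $\rho$-neighbourhood of each plane through $0$ has $\sigma$-measure at most $\varrho^{-\eps_0}\rho^{\alpha_1}$. Then, for all directions outside a set of $\sigma$-measure at most $\varrho^{\eps_0}$, and all $S'\subset S$ with $|S'|\ge\varrho^{\eps_0}|S|$, at least $\varrho^{-\alpha/3-\eps_0}$ intervals of length $\varrho$ are needed to cover the projection of $S'$.
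\end{theorem*}

\begin{proposition}\label{increment}
For $0<\alpha<3$ there is $\eps>0$ such that the following holds for small $\varrho$. Let $\nu\le\nu'$ be finitely supported measures on $X$ of mass at most $1$. Suppose that
\begin{equation}\label{reg}
\operatorname{supp}\nu\subset\{\hgt\le1/\varrho\},\qquad\nu(B(x,\varrho^b))\le\varrho^{b\alpha-\eps}\quad(x\in X,\ 2\le b\le5).
\end{equation}
Let $\sigma$ be a probability measure on $[-C,C]$ with $\sigma(B(z,r))\le Cr^s$ for all $z,r$. Then, for $(x,z)$ outside a set of $\nu\times\sigma$-measure at most $\varrho^\eps$,
$$\nu'\{x':d(x'A(z,\varrho),xA(z,\varrho))\le2\varrho^4\}\le\varrho^{4\alpha+\eps}.$$
\end{proposition}
\begin{proof}
Take $\eps_0$ from the projection theorem with $\alpha_1=\min(\alpha,s/2)$. Put $\eps_1=\eps_0/20$, let $\lambda$ be a small multiple of $\eps_1$, and put $\eps=s\lambda/4$.

For a partition $\mathcal P$ of $\operatorname{supp}\nu$, define $\II(\mathcal P)(x)$ by $\nu(\mathcal P(x))=\varrho^{\II(\mathcal P)(x)}$. Each of the following holds outside a set of $\nu$-measure at most $\varrho^\lambda$.
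\begin{itemize}
\item[(I1)] If every atom of $\mathcal Q$ meets at most $\varrho^{-\lambda'}$ atoms of $\mathcal P$, then $\II(\mathcal P)\le\II(\mathcal Q)+\lambda'+\lambda$.
\item[(I2)] If $\mathcal P$ and $\mathcal Q$ refine $\mathcal R$, then $\II(\mathcal P\vee\mathcal Q)+\II(\mathcal R)\le\II(\mathcal P)+\II(\mathcal Q)+\lambda$.
\end{itemize}
Both follow from Markov's inequality. Indeed, the $\nu$-integral of $\nu(\mathcal Q(x))/\nu(\mathcal P(x))$ is at most $\varrho^{-\lambda'}$, and that of $\nu(\mathcal P(x))\nu(\mathcal Q(x))/(\nu((\mathcal P\vee\mathcal Q)(x))\nu(\mathcal R(x)))$ is at most $1$.

\medskip\noindent\textbf{Step 1. Linearization.}
Let $\mathcal D_3$ be a partition into cells of diameter at most $\varrho^3$, such that each $\varrho^3$-ball meets $O(1)$ cells. In each cell fix a point $x_0$ and write $x=x_0\exp Z$ with $|Z|\lesssim\varrho^3$. Let $\mathcal D_4$ and $\mathcal D_5$ refine $\mathcal D_3$ by dyadic cubes of side $\asymp\varrho^4$ and $\asymp\varrho^5$ in the variable $Z$. Put $\II_b=\II(\mathcal D_b)$. By \eqref{reg}, $\II_b\ge b\alpha-\eps_1/2$ everywhere.

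Let $\mathcal S_z$ refine $\mathcal D_3$ by the value of $Z(z)$ to precision $\varrho^5$. Let $\mathcal T_z$ refine $\mathcal D_3$ by $(Z(z),Z'(z))$ to precision $\varrho^4$. Put $\mathcal B_z=\mathcal S_z\vee\mathcal T_z$.

If $x_1A(z,\varrho)$ and $x_2A(z,\varrho)$ are $4\varrho^4$-close, then $x_2=x_1\exp Z_0$, where $Z_0(\zeta)=\varrho V((\zeta-z)/\varrho)$ and $|V|\lesssim\varrho^4$. Thus $Z_0(z)$, $Z_0'(z)$ and $|Z_0|$ are $O(\varrho^5)$, $O(\varrho^4)$ and $O(\varrho^3)$, respectively. If $x_1,x_2$ lie in one cell, their coordinates differ by $Z_0+O(\varrho^6)$, by (X2). So, for each $x'$, the set of $x\in\operatorname{supp}\nu$ with $d(x'A(z,\varrho),xA(z,\varrho))\le2\varrho^4$ meets $O(1)$ atoms of $\mathcal B_z$.

By Fubini, the $\nu'$-mass in the statement, divided by $\nu(\mathcal B_z(x))$, has $\nu$-integral $O(1)$. It therefore suffices to prove that $\II(\mathcal B_z)\ge4\alpha+\eps_1/4$ outside a set of measure $O(\varrho^{s\lambda/3})$. From now on we ignore sets of that measure. Apply (I2) to $\mathcal B_z$ and $\mathcal D_4\vee\mathcal T_z$ over $\mathcal T_z$, and then use (I1). This gives
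\begin{equation}\label{chain}
\II(\mathcal B_z)\ge\II(\mathcal T_z)+\II(\mathcal S_z\vee\mathcal D_4)-\II_4-O(\lambda).
\end{equation}

\noindent\textbf{Step 2. No dimension is lost.}
Three independent samples $z_1,z_2,z_3$ of $\sigma$ are $\varrho^\lambda$-separated, except with probability $O(\varrho^{s\lambda})$. The values $Z(z_i)$ then form coordinates with distortion $\varrho^{-O(\lambda)}$. By (I1) and (I2),
$$\sum_i\big(\II(\mathcal S_{z_i}\vee\mathcal D_4)-\II_4\big)\ge\II_5-\II_4-O(\lambda).$$
Next write $Z=\sum c_i(\zeta-z_i)^2$, and let $\mathcal C_i$ refine $\mathcal D_3$ by $c_i$ to precision $\varrho^4$. Two applications of (I2) give
$$\sum_{i<j}\II(\mathcal C_i\vee\mathcal C_j)\ge2\II(\mathcal C_1\vee\mathcal C_2\vee\mathcal C_3)+\II_3-2\lambda.$$
Each atom of $\mathcal T_{z_1}$ meets $\varrho^{-O(\lambda)}$ atoms of $\mathcal C_2\vee\mathcal C_3$, and symmetrically. So (I1) yields $\sum_i\II(\mathcal T_{z_i})\ge2\II_4+\II_3-O(\lambda)$.

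We deduce that
\begin{equation}\label{sub}
\II(\mathcal S_z\vee\mathcal D_4)-\II_4\ge\tfrac13(\II_5-\II_4)-O(\lambda),\qquad\II(\mathcal T_z)\ge\tfrac13(\II_3+2\II_4)-O(\lambda).
\end{equation}
Indeed, if $e(x)$ is the $\sigma$-measure of the $z$ violating one of these inequalities, then $\int e^3\,d\nu\lesssim\varrho^{s\lambda}$, and H\"older's inequality applies. By \eqref{chain} and \eqref{sub}, we are done at points where $\II_3+\II_4+\II_5\ge12\alpha+\eps_1$.

\medskip\noindent\textbf{Step 3. The gain.}
All other points lie in the set $E$ where $\II_4\le4\alpha+2\eps_1$ and $\II_5\le5\alpha+2\eps_1$. We may ignore the cubes $Q\in\mathcal D_4$ with $\nu(E\cap Q)<\varrho^{\eps_1}\nu(Q)$. For any other $Q$, let $S$ consist of the centres of the $\mathcal D_5$-atoms in $E\cap Q$, rescaled to the unit ball.

These atoms have masses between $\varrho^{5\alpha+2\eps_1}$ and $\varrho^{5\alpha-\eps_1}$. So $|S|\ge\varrho^{-\alpha+4\eps_1}$, and by \eqref{reg} a $\rho$-ball contains $O(\rho^\alpha\varrho^{-7\eps_1}|S|)$ points of $S$. The direction of $(1,z,z^2)$ lies within $\rho$ of a given plane with probability $O(\rho^{s/2})$. Thus the projection theorem applies.

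The points of $Q$ where $\II(\mathcal S_z\vee\mathcal D_4)-\II_4<\alpha/3+\eps_0/2$ lie in at most $\varrho^{-\alpha/3-\eps_0/2}$ slabs. For non-exceptional $z$, these slabs meet fewer than $\varrho^{\eps_0}|S|$ of our atoms, which have total mass at most $\varrho^{\eps_0-3\eps_1}\nu(Q)$. At the remaining points, \eqref{chain} and \eqref{sub} give $\II(\mathcal B_z)\ge4\alpha+\eps_0/2-\eps_1-O(\lambda)$.
\end{proof}

To apply this, we freeze a suffix. For $u\in W_t$ choose $y_u\in f_u(K)$, and put $x_{w,u}=x_t(w,y_u)$ and $\nu_u'=\sum_wp_w\delta_{x_{w,u}}$. Let $\sigma_u$ be the law of $z=e^t(y-y_u)$ when $y$ has law $\mu_u/p_u$. Since $\mu_u\le\mu$, these measures satisfy the hypothesis on $\sigma$ with a uniform constant. By Taylor's formula, for $y\in f_u(K)$ and $0<\varrho\le1$,
\begin{equation}\label{freeze}
d\big(x_{t+\log(1/\varrho)}(w,y),\ x_{w,u}A(z,\varrho)\big)\lesssim e^{-t}/\varrho.
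\end{equation}

Suppose that $\mathbf P(\alpha')$ holds for every $\alpha'<\alpha$. Fix $\eps>0$, take $\varrho=e^{-\theta m}$ with $\theta$ small, and let $t\ge L(m)+Tm$ with $T$ large. Call $(w,u)$ \emph{regular} if $\hgt(x_{w,u})\le1/\varrho$ and $\nu_u'(B(x_{w,u},2\varrho^b))\le\varrho^{b\alpha-\eps}$ for all $b\in[2,5]$. Irregular pairs are negligible. This follows from Lemma \ref{height}, from \eqref{freeze} with $1$ in place of $\varrho$, and from $\mathbf P(\alpha')$ at the scales $\varrho^b$, where $\alpha'$ is close to $\alpha$ and $b$ runs over a fine finite grid in $[1,5]$. The part $\nu_u$ of $\nu_u'$ that comes from regular pairs satisfies \eqref{reg}.

If $\alpha<3$, Proposition \ref{increment} and \eqref{freeze} now show that $M_{t+\log(1/\varrho)}^{\varrho^4}>\varrho^{4\alpha+\eps}$ is negligible. So $\mathbf P(\alpha+\eps/4)$ holds. By Lemma \ref{initial}, we conclude that $\mathbf P(\alpha)$ holds for every $\alpha<3$.

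\subsection{From high dimension to equidistribution}
\begin{proof}[Proof of Theorem \ref{eq}]
Assume that $\int\varphi\,dm_X=0$ and $\|\varphi\|_{\Lip}\le1$. Put $c_1=\min(c_0,s)/10$, and form the measures $\nu_u$ with $\alpha=3$ and $\eps=c_1$. Define $t$ by $\eta=\varrho e^{-m-t}$; this $t$ is admissible once $T$ is increased by $2$. Take $U=\{wu:w\in W_m,\ u\in W_t\}$. By \eqref{freeze} and bounded distortion,
$$\int\varphi(\Gamma A(x,\eta))\,d\mu_{wu}(x)=p_{wu}\big(\Phi_{u,b}(x_{w,u})+O(e^{-t}/\varrho)\big),\qquad\Phi_{u,b}(x)=\int\varphi(xA(z,\varrho b))\,d\sigma_u(z).$$
Here $b=e^{-m}/f_w'(y_u)$, so $|b|\asymp1$. Also $p_{wu}\asymp p_wp_u$. Round $b$ to a multiple of $\varrho^{c_1}$, at a cost $O(\varrho^{c_1})$.

For fixed $u$ and $b$, (X3) gives
$$\|\Phi_{u,b}\|_2^2\lesssim\iint(1+|z-z'|/\varrho)^{-c_0}\,d\sigma_u(z)\,d\sigma_u(z')\lesssim\varrho^{5c_1}.$$
The function $\Phi_{u,b}$ is $O(1/\varrho)$-Lipschitz. By Chebyshev's inequality and (X2), the set where $|\Phi_{u,b}|>\varrho^{c_1}$ and $\hgt\le1/\varrho$ is covered by $O(\varrho^{3c_1-6})$ balls of radius $\varrho^2$. By \eqref{reg} its $\nu_u$-mass is $O(\varrho^{2c_1})$. Sum over the $O(\varrho^{-c_1})$ values of $b$, and add the negligible mass of the irregular pairs.
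\end{proof}

\section{An upper bound for the Hausdorff dimension of $W(\psi)\cap K$}\label{upper}

\begin{proposition}\label{cusp}
There is $\beta_0>0$ such that, for $0<\beta<\beta_0$, $\eps>0$, small $\eta$ and $Y\asymp\eta^{-\beta}$,
$$\mu\{x:\hgt(\Gamma A(x,\eta))\ge Y\}\lesssim Y^{-1+\eps}.$$
\end{proposition}

Theorem \ref{eq} gives this unless $L(m)$ is large. For those scales we need a local limit estimate that is uniform over finite orbits.

\subsection{Distribution in finite orbits}
In this subsection $\F$ has a finite orbit $\Gamma gH$, and $H'$ is as in \S\ref{finiteorbit}. The group $\Gamma'=gH'g^{-1}\subset\PSL_2(\Z)$ is finitely generated and Zariski dense. Since $gHg^{-1}$ normalizes it, $gHg^{-1}\subset\PGL_2(\Q)$ by Skolem--Noether. As in Theorem \ref{main}(1), $gK$ consists of badly approximable numbers. So $K$ is Lebesgue null, and regularity forces $s<1$. We quote two results.

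\begin{theorem*}[Nori \cite{No}; Bourgain and Varj\'u \cite{BV}]
Let a finite set generate a Zariski dense subgroup of $\SL_2(\Z)$. Its images in $\SL_2(\Z/D\Z)$, $D\in\N$, generate subgroups of bounded index, and the corresponding Cayley graphs form an expander family.
\end{theorem*}

\begin{theorem*}[Dyatlov and Jin {\cite[Theorem 1]{DJ}}]
Let $0<s<1$ and $|\tau|>1$. Let $\sigma_1,\sigma_2$ be measures on compact intervals $I_1,I_2$, with $\sigma_i(B(x,r))\le Cr^s$ for $r\ge1/|\tau|$, and $\sigma_i(B(x,r))\ge r^s/C$ if also $r\le1$ and $x\in\operatorname{supp}\sigma_i$. Let $a,\Phi$ be smooth on $I_1\times I_2$, with $\Phi$ real and $\partial_1\partial_2\Phi\ne0$. Then the operator $L^2(\sigma_2)\to L^2(\sigma_1)$ with kernel $ae^{i\tau\Phi}$ has norm $O(|\tau|^{-\eps_0})$. Here $\eps_0\in(0,1)$ and the implied constant depend only on $s,C,I_1,I_2,a,\Phi$.
\end{theorem*}

The use of this fractal uncertainty principle to bound transfer operators is in the spirit of Dyatlov and Zworski \cite{DZ}.

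\begin{lemma}\label{llt}
Let $\q\in\PGL_2(\Q)$ and $\mathcal O=\Gamma\q gH$. For all $x_1,x\in\mathcal O$, $y\in K$, $k\ge1$, words $w_1$, and intervals $I'$ of length $\delta\le1$,
$$\sum\{P_w(y):|w|=k,\ x_1f_w=x,\ \log|f_{w_1w}'(y)|\in I'\}\lesssim\frac{\delta\sqrt k}{|\mathcal O|}+\delta^{-1}e^{-ck}.$$
The constants do not depend on $\q$.
\end{lemma}
\begin{proof}
Let $H$ act on $\ell^2(\mathcal O)$ on the right by permutations. On Lipschitz maps $F:K\to\ell^2(\mathcal O)$ define
$$\LL_\tau F(y)=\sum_jP_j(y)|f_j'(y)|^{i\tau}F(f_jy)f_j,\qquad\|F\|_\tau=\|F\|_\infty+\frac{\Lip F}{1+|\tau|}.$$
Bounded distortion gives
\begin{equation}\label{LY}
\|\LL_\tau^kF\|_\infty\le\|F\|_\infty,\qquad\Lip(\LL_\tau^kF)\le C_1(1+|\tau|)\|F\|_\infty+C_1e^{-ck}\Lip F.
\end{equation}
The same bounds, with $\tau=0$, hold for the lazy operator $\tilde\LL=(1+\LL_0)/2$.

\medskip\noindent\textbf{Step 1. Frequency zero.}
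The set $\mathcal O$ is identified with a finite subset of $\Gamma\backslash\PGL_2(\Q)$, so $\Gamma'$ acts on it through a congruence quotient. By the Bourgain--Varj\'u theorem, a vector that is almost invariant under the $f_i$ is close to an $H'$-invariant one. On the $H'$-invariant vectors, $H$ acts through the fixed finite group $H/H'$. Hence there is $\eps>0$, independent of $\q$, such that every $\phi\in\ell^2(\mathcal O)$ of mean zero has $\|\phi f_i-\phi\|\ge\eps\|\phi\|$ for some $i$. For this $i$, $\|\phi f_i+\phi\|\le(2-\eps^2/4)\|\phi\|$.

Let $F$ take mean zero values, with $\|F\|_\infty\le1$ and $\Lip F\le2C_1$. Fix a word $u_0$ so long that $F$ varies by less than $\eps^2/100$ on $f_{u_0}(K)$, and put $\phi=F(f_{u_0}y)f_{u_0}$. In the expansion of $\tilde\LL^{|u_0|+1}F(y)$, the words $u_00$ and $u_0i$ contribute $\phi$ and, up to this error, $\phi f_i$. Their weights are bounded below, so $\|\tilde\LL^{|u_0|+1}F\|_\infty\le1-c$. By \eqref{LY}, a bounded number of further steps brings the Lipschitz constant below $2C_1(1-c)$. Iterating, $\tilde\LL^kF$ decays exponentially. Apply this to the constant map $\delta_{x_1}-1/|\mathcal O|$ and use \eqref{lazy}:
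\begin{equation}\label{zero}
(\LL_0^k\delta_{x_1})(y)(x)\lesssim\sqrt k/|\mathcal O|+e^{-ck}.
\end{equation}

\noindent\textbf{Step 2. High frequencies.}
Let $|\tau|$ be large and $\|F\|_\tau\le1$. Choose $k_0\asymp\log|\tau|$ so that $e^{-ck_0}\le|\tau|^{-2}$ in \eqref{LY}, and $r_w\le|\tau|^{-2}$ for $|w|=k_0$. Fix $y_0\in K$ and put $\vartheta_w=\D_1f_w(y_0)$. Then
$$f_w=A_0(w,y_0)\circ\frac{\zeta}{1-\vartheta_w\zeta/2},\qquad\zeta=y-y_0.$$
The $\vartheta_w$ lie in a compact interval on which $1-\vartheta\zeta/2\asymp1$ for all $y\in I$.

The measure $\sigma_2=\sum_{|w|=k_0}r_w^s\delta_{\vartheta_w}$ is $s$-regular at scales $r\in[1/|\tau|,1]$. To see this, group the words by their shortest suffix $u$ with $r_u\le r$. Each group has mass $\asymp r^s$ and lies within $O(r)$ of $\vartheta_u$. If $|\vartheta_u-\vartheta_{u'}|\lesssim r$, the displayed formula shows that $f_{u'}f_u^{-1}$ is bounded. Since $H$ is discrete, only $O(1)$ groups meet an $r$-ball.

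In the expansion of $\LL_\tau^{k_0}F(y)$, replace $(\chi F)(f_wy)$ by $(\chi F)(f_wy_0)$, at a total cost $O(1/|\tau|)$. The result has the form
$$\chi(y)^{-1}\int(1-\vartheta\zeta/2)^{-2s-2i\tau}F_1(\vartheta)\,d\sigma_2(\vartheta),\qquad\|F_1\|_\infty\lesssim1.$$
The phase $-2\log(1-\vartheta\zeta/2)$ has mixed derivative $(1-\vartheta\zeta/2)^{-2}\ne0$. The Dyatlov--Jin theorem, applied in each coordinate of $\ell^2(\mathcal O)$, gives $\|\LL_\tau^{k_0}F\|_{L^2(\mu)}\lesssim|\tau|^{-\eps_0}$.

Any map $F_2$ with $\Lip F_2\lesssim|\tau|$ satisfies $\|\LL_\tau^{k_0}F_2\|_\infty\lesssim\int\|F_2\|\,d\mu+1/|\tau|$. Together with \eqref{LY}, this gives $\|\LL_\tau^{3k_0}F\|_\tau\lesssim|\tau|^{-\eps_0}$. Iterating, we find a constant $\tau_0$ such that
\begin{equation}\label{high}
\|\LL_\tau^k\|_\tau\lesssim|\tau|e^{-ck}\qquad(|\tau|\ge\tau_0,\ k\ge1).
\end{equation}

\noindent\textbf{Step 3. Fourier inversion.}
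Majorize $1_{I'}$ by a nonnegative function whose Fourier transform is $O(\delta)$ and supported in $|\tau|\lesssim1/\delta$. The sum in the lemma is then
$$\lesssim\delta\int_{|\tau|\lesssim1/\delta}\big|(\LL_\tau^kF_\tau)(y)(x)\big|\,d\tau,\qquad F_\tau=|f_{w_1}'|^{i\tau}\delta_{x_1}.$$
We have $\|F_\tau\|_\tau\lesssim1$. For $|\tau|\le\tau_0$ the integrand is at most the left side of \eqref{zero}. For larger $\tau$ use \eqref{high}.
\end{proof}

\subsection{Cusp excursions}
\begin{proof}[Proof of Proposition \ref{cusp}]
Write $\eta=e^{-n}$ and $m=\kappa^{-1}\log Y$. If $n\ge L(m)+Tm$, apply Theorem \ref{eq} to a Lipschitz cutoff of $\log\hgt$, and use (X1).

Otherwise $L(m)>n-Tm$, which is positive if $\beta_0$ is small. So $\F$ has a finite orbit, and there is $\q$ with
$$N(\q)\le e^{C_0m},\qquad\q g\exp Z=1,\qquad|Z|\lesssim e^{Tm-n}.$$
We must bound the weight of the words $w\in W_n$ with $\hgt(\Gamma f_w)\gtrsim Y$. The exponents in the expressions $Y^{O(1)}$ below do not depend on $\beta$. For $\beta_0$ small, these quantities are therefore smaller than $e^{cn}$, for any prescribed $c>0$.

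\medskip\noindent\textbf{Step 1. Reduction to horocycles.}
Put $\mathcal O=\Gamma\q gH$ and $x_w=\Gamma\q gf_w$. Then
$$\Gamma f_w=x_w\exp(\Ad(f_w^{-1})Z),\qquad\Ad(f_w^{-1})Z=(Z\circ f_w)/f_w'.$$
Write $w=w_1w_2w_3$, where $w_1\in W_{n/3}$ and $w_3$ is the shortest suffix with $r_{w_3}\le e^{-n/3}$. Then $k=|w_2|\asymp n$. Fix $y\in K$ and set
$$S=e^nZ(f_{w_1}y),\qquad\n=f_{w_3}'(y)/f_{w_3}',\qquad t_w=e^{-n}/f_w'(y).$$
Here $|S|\lesssim e^{Tm}$ and $|t_w|\asymp1$. The polynomial $\n$ is a multiple of a square, so it is a nilpotent element of the Lie algebra. Bounded distortion gives
$$\Ad(f_w^{-1})Z=t_wS\n+O(e^{Tm-n/3}).$$
Hence $\hgt(\Gamma f_w)\asymp\hgt(x_w\exp(tS\n))$ whenever $|t-t_w|\lesssim\delta:=e^{-Tm}$.

Fix $w_1$, $w_3$ and $k$, and apply Lemma \ref{llt} to $w_2$ at the point $f_{w_3}y$. We see below that $|\mathcal O|\le Y^{O(1)}$, so the second term of the lemma is smaller than the first. Now average over $w_1$ and $w_3$, and sum over $k$. The weight we want is at most $n^{O(1)}$ times the maximum, over $w_1$ and $w_3$, of
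\begin{equation}\label{target}
\frac1{|\mathcal O|}\sum_{x\in\mathcal O}\mathrm{Leb}\{|t|\le C:\hgt(x\exp(tS\n))\gtrsim Y\}.
\end{equation}

\noindent\textbf{Step 2. The basic orbit.}
We claim that, for $\Lambda\in\Gamma gH$ and $\rho>0$,
\begin{equation}\label{horo}
\sum_{0\ne\xi\in\Lambda}\mathrm{Leb}\{|t|\le C:\|\xi\exp(tS\n)\|\le\rho\}\lesssim\rho^2.
\end{equation}
There are finitely many $\Lambda$, so this is clear if $|S|\lesssim1$. Otherwise write $w_3=w'u$ with $r_u\asymp1/|S|$. The vector field $\n'=\Ad(f_u)(S\n)=Sf_{w_3}'(y)/f_{w'}'$ has size $\asymp1$ throughout $I$. We have $\xi\exp(tS\n)=\xi'(1+t\n')f_u$, where $\xi'=\xi f_u^{-1}$ runs over another lattice of $\Gamma gH$.

Put $z=f_uy$, and let $\mathbf e$ be the column vector $(z,1)$. Since $A(z,r_u)^{-1}f_u$ is bounded, \eqref{dani} shows that the condition in \eqref{horo} forces
$$\|\xi'\|\lesssim\rho r_u^{-1/2},\qquad|\xi'\mathbf e+t\,\xi'\n'\mathbf e|\lesssim\rho r_u^{1/2}.$$
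Now $|\det(\mathbf e,\n'\mathbf e)|=|\n'(z)|\asymp1$. So the second inequality holds for a set of $t$ of measure $O(\rho r_u^{1/2}/\|\xi'\|)$. Summing over $\xi'$ proves \eqref{horo}.

\medskip\noindent\textbf{Step 3. Sublattices.}
Let $D=Y^{O(1)}$ be the absolute determinant of the primitive integer matrix representing $\q$, and write $H=\bigsqcup_jH'h_j$. Every point of $\mathcal O$ has the form $D^{-1/2}\Lambda'gh_j$, where $\Lambda'\subset\Z^2$ has cyclic quotient of order $D$. These sublattices are parametrized by $\mathbb P^1(\Z/D\Z)$. They number $D\prod_{p\mid D}(1+1/p)$, and $\SL_2(\Z/D\Z)$ permutes them transitively. By the bounded index statement above, $D\lesssim|\mathcal O|\lesssim D^2$.

If $\xi$ is primitive, the vector $d\xi$ belongs to $O(D^\eps\gcd(d,D))$ of these sublattices. Apply \eqref{horo} to $\Lambda=\Z^2gh_j$, with $\rho\asymp d^{-1}\sqrt{D/Y}$. This bounds \eqref{target} by a constant times
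$$\frac1D\sum_{d\ge1}D^\eps\gcd(d,D)\frac{D}{Yd^2}\lesssim\frac{D^{2\eps}}Y.$$
As $\eps$ is arbitrary and $n\lesssim\log Y$, the proposition follows.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{main} and \ref{general}]
Put $\beta=(v-1)/(v+1)$, so that the right side of \eqref{formula} is $s-\beta$. Assume that $\beta<\min(\beta_0,s)$. For $Q=2^k$ large, put $\eta=2(Q/2)^{-1-v}$, so that $Q^2\eta\asymp\eta^\beta$.

Consider the reduced fractions with $Q/2\le q\le Q$ that lie within $\eta/2$ of $K$. The $\eta$-balls around them are disjoint, and each has measure $\gtrsim\eta^s$. By \eqref{dani}, on these balls $\hgt(\Gamma A(x,\eta))\ge1/(2Q^2\eta)$. Proposition \ref{cusp} shows that there are $O(\eta^{\beta-s-\eps})$ such fractions. Every irrational point of $W(v)\cap K$ lies in these balls for infinitely many $k$. Hence $\dim_H(W(v)\cap K)\le s-\beta$. Finally, if $\psi$ has lower order $v$, then $W(\psi)\subset W(v')$ for every $v'<v$.
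\end{proof}

\section{A lower bound for the Hausdorff dimension of $W(\psi)\cap K$}\label{lower}
There is a constant $C_2$ such that $L(m)\le C_2m$ for arbitrarily large $m$. Otherwise $L(m)/m\to\infty$. The minimizers $\q_m$ and $\q_{m+1}$ in the definition of $L$ would then be too close to be distinct, for all large integers $m$. This would make $g$ rational. If $\F$ is not of Liouville type, we can choose $C_2$ so that $L(m)\le C_2m$ for all $m\ge1$.

Call $\eta=e^{-(T+C_2)m}$ \emph{admissible} if $L(m)\le C_2m$, and put $\kappa'=\kappa/(T+C_2)$. For admissible $\eta$, Theorem \ref{eq} holds with error $O(\eta^{\kappa'})$, and its words satisfy $r_u\lesssim\eta^{1-s}$. Let $E(Q,\eta)$ be the union of the intervals $[p/q-\eta,p/q+\eta]$ over reduced fractions with $Q/2\le q\le Q$.

\begin{proposition}\label{low}
Let $0<\beta<\min(\kappa',s)$. If $\eta_k\to0$ are admissible and $Q_k^2\eta_k\asymp\eta_k^\beta$, then
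$$\dim_H\big(K\cap\limsup_kE(Q_k,\eta_k)\big)\ge s-\beta.$$
\end{proposition}
\begin{proof}
\textbf{Part I. One scale.}
We drop the index $k$. Fix a Lipschitz function $F\ge0$, not identically zero, supported in $\{(a,b):1/2\le a\le1,\ |b|\le a\}$. Put
$$\varphi(\Gamma g)=\sum_{\xi\in\Z^2\text{ primitive}}F\big(\xi g/(Q\sqrt\eta)\big).$$
For small $\eta$ at most one term is nonzero, so $\|\varphi\|_{\Lip}\lesssim1$. By Siegel's mean value formula, $\bar\varphi=\int\varphi\,dm_X\asymp\eta^\beta$. If $\varphi(\Gamma A(x,\eta))>0$, then $x\in E=E(Q,\eta)$.

Call $u\in U$ \emph{good} if $\int\varphi(\Gamma A(x,\eta))\,d\mu_u\le2p_u\bar\varphi$. Define a continuous function $h$ on $\Omega$ by $h(\omega)=\varphi(\Gamma A(\pi\omega,\eta))/\bar\varphi$ on good cylinders, and $h=0$ elsewhere. By Theorem \ref{eq},
$$\sum_{u\in U}\Big|\int_{[u]}h\,d\tilde\mu-p_u\Big|\lesssim\eta^{\kappa'-\beta}.$$
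So $h\tilde\mu\to\tilde\mu$ weakly as $k\to\infty$.

The measure $\lambda=\pi_*(h\tilde\mu)$ is supported on $K\cap E$. We claim that
\begin{equation}\label{frost}
\lambda(B)\lesssim r^{s-\beta}\qquad\text{for every ball $B$ of radius $r\le1$}.
\end{equation}
If $r\ge\eta^{1-s}$, sum over the good cylinders meeting $B$ to get $\lambda(B)\lesssim r^s$. For smaller $r$, use $\lambda(B)\lesssim\eta^{-\beta}\mu(B\cap E)$. The fractions are $Q^{-2}$-separated, so regularity gives
$$\mu(B\cap E)\lesssim\begin{cases}r^s,&r\le\eta,\\ \eta^s,&\eta\le r\le Q^{-2},\\ (rQ^2\eta)^s,&r\ge Q^{-2}.\end{cases}$$
In the first two ranges \eqref{frost} follows at once. In the third we obtain $\lambda(B)\lesssim r^s\eta^{-\beta(1-s)}\le r^{s-\beta}$, because $r\le\eta^{1-s}$.

\medskip\noindent\textbf{Part II. The limit measure.}
We argue as in the Frostman-type lemma of Persson and Reeve \cite{PR}. Fix $0<d<s-\beta$, and choose $C$ with $\mu(I')\le C|I'|^d$ for all intervals $I'$. We choose $k_1<k_2<\cdots$ inductively so that $\lambda_j=\pi_*(h_{k_1}\cdots h_{k_j}\tilde\mu)$ satisfies
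$$|\lambda_j(\R)-1|\le\tfrac12(1-2^{-j}),\qquad\lambda_j(I')\le(C+1-2^{-j})|I'|^d\quad\text{for all intervals }I'.$$
Suppose that $k_1,\dots,k_j$ have been chosen. The product $h_{k_1}\cdots h_{k_j}$ is bounded. By \eqref{frost}, the second condition for $\lambda_{j+1}$ holds on all intervals shorter than some $r_0>0$, whatever the value of $k_{j+1}$. The product is also continuous, so $\lambda_{j+1}\to\lambda_j$ weakly as $k_{j+1}\to\infty$. As $\lambda_j$ has no atoms, this convergence is uniform over intervals. Hence both conditions hold once $k_{j+1}$ is large.

Any weak limit of the $\lambda_j$ has mass at least $1/2$, is supported on $K\cap\bigcap_jE(Q_{k_j},\eta_{k_j})$, and gives each interval $I'$ mass $O(|I'|^d)$. The mass distribution principle finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $\beta=(v-1)/(v+1)<\min(\beta_0,\kappa',s)$. Take admissible $\eta_k\to0$ and define $Q_k$ by $\eta_k=Q_k^{-1-v}/2$. Then $\limsup E(Q_k,\eta_k)\subset W(v)$. Proposition \ref{low} gives the lower bound in \eqref{formula}, and \S\ref{upper} gives the upper bound.
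\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The upper bound was proved in \S\ref{upper}. Suppose that $\F$ is not of Liouville type, so that every small $\eta$ is admissible. For $v'$ slightly larger than $v$, there are integers $Q_k\to\infty$ with $\psi(Q_k)\ge Q_k^{-v'}$. Put $\eta_k=Q_k^{-1-v'}/2$. By monotonicity, $\limsup E(Q_k,\eta_k)\subset W(\psi)$. Apply Proposition \ref{low} and let $v'\downarrow v$.

Now suppose that $\F$ is of Liouville type. Choose $\q_k$ with $d(\q_kg,1)\le\eta_k:=N(\q_k)^{-k}$ and $N(\q_k)$ rapidly increasing. If $r_w\asymp\eta_k$, then $\Gamma f_w$ is at bounded distance from $\Gamma\q_kgf_w$. Since $\Gamma gH$ is finite, the latter point has height $O(N(\q_k)^2)$. Thus
$$\hgt(\Gamma A(x,\eta_k))\lesssim\eta_k^{-2/k}\qquad\text{for all }x\in K.$$
Put $Q_k=\eta_k^{-1/(v+1)}$, and let $\psi(q)=Q_k^{-v}$ for $Q_{k-1}<q\le Q_k$. This function is non-increasing and has lower order $v$. By \eqref{dani}, a solution of $|qx-p|<\psi(q)$ in this range gives $\hgt(\Gamma A(x,\eta_k))\ge\eta_k^{-(v-1)/(v+1)}/2$. For $x\in K$ this is impossible when $k$ is large. So $W(\psi)\cap K=\emptyset$.
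\end{proof}

\end{document}
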